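\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\lrd}{L^2(\R^d)}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Complete Gabor Systems with Arbitrary Windows]{Every Window Generates a Complete Gabor System over Almost Every Lattice of Density at Least One}
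\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be an arbitrary non-zero function in $\lrd$. We prove that the time-frequency shifts of $g$ are complete in $\lrd$ along almost every lattice of covolume $v\le 1$, and that they are $\ell^2$-independent along almost every lattice of covolume $v\geq 1$. For $m$ linearly independent windows the threshold is $m$. Thus the necessary density conditions of Gabor analysis are generically sufficient, in every dimension and without any hypothesis of smoothness or decay. At the critical covolume, symmetric orthogonalization turns any given window into the generator of an orthonormal basis for almost every lattice.

The result applies to all square-integrable representations of two-step nilpotent Lie groups. It fails for a group of step three.
\end{abstract}

\maketitle

\section{Introduction}

Von Neumann proposed in 1932, and Gabor again in 1946, to represent every function on the line by the phase space shifts of one Gaussian along a lattice. In present terminology, for $z=(x,\xi)\in\R^{2d}$ let
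\[
 \pi(z)f(t)=e^{2\pi i\xi\cdot(t-x/2)}f(t-x),\qquad f\in\lrd .
\]
This is the Schr\"odinger representation of the Heisenberg group, taken modulo the center. A tuple of windows $\bg=(g_1,\dots,g_m)$ in $\lrd$ and a lattice $\Lambda\subseteq\R^{2d}$ generate the Gabor system
\[
 \cG(\bg,\Lambda)=\bigl(\pi(\lambda)g_j\bigr)_{\lambda\in\Lambda,\ 1\le j\le m}.
\]
The system is \emph{complete} if its span is dense in $\lrd$. For square-summable coefficients the series $\sum c_{\lambda,j}\pi(\lambda)g_j$ always converges as a tempered distribution. The system is \emph{$\ell^2$-independent} if this sum vanishes only for $c=0$. By the density theorem, completeness forces $\covol(\Lambda)\le m$ and $\ell^2$-independence forces $\covol(\Lambda)\ge m$; see \cite{Ri,Be}.

Gr\"ochenig and Rottensteiner \cite{GR} asked which unitary representations have an orthonormal basis in some orbit. They constructed such bases for the square-integrable representations of graded nilpotent groups with one-dimensional center; see also \cite{Ou}. Their stated motive was to understand how dense a spanning part of an orbit has to be. In their work, as in the existence theorems of \cite{Be,CP}, the generator is manufactured to fit the index set. In the problem of von Neumann and Gabor, and in most applications, it is the generator that is given. One then wants to know whether density is the only obstruction.

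For a prescribed window this is understood in special cases. In dimension $d=1$ the Gaussian generates a complete system whenever $\covol(\Lambda)\le1$ \cite{Pe,BBGK}. Gr\"ochenig, Haimi and Romero \cite{GHR} extended this to finite sums of Hermite functions, and to related windows, over rational lattices. The stronger frame property has been decided for particular windows, recently for the first Hermite function over rectangular lattices \cite{FP}. For $d\ge2$ even the Gaussian is difficult. Its frame property is not determined by the density \cite{GL20}, and the best published result for generic lattices that we know, due to Luef and Wang \cite{LW}, gives a frame when $\covol(\Lambda)<d!/d^d$.

For general windows, Linnell \cite{Li} proved that finite parts of a lattice Gabor system with one non-zero window are linearly independent. This holds at every density and says nothing about completeness. Bownik and van Velthoven \cite{BV1,BV2} obtain frames and Riesz sequences of nearly critical density for every non-zero smooth vector, but their index sets are adapted to the vector and need not be lattices. We know of no earlier result that provides, for an arbitrary $g\in\lrd\setminus\{0\}$, even one lattice over which $g$ generates a complete system.

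Simple examples show that one cannot hope for all lattices. The natural question is therefore the following.

\emph{Given arbitrary windows, are the necessary density conditions also sufficient for a typical lattice?}

We show that they are. The lattices of covolume $v$ in $\R^{2d}$ form a space $X_v\cong \SL(2d,\R)/\SL(2d,\Z)$, and ``almost every'' refers to its invariant probability measure.

\vspace{3mm}
\noindent\textbf{Theorem 0.} \emph{Let $g_1,\dots,g_m\in\lrd$ be linearly independent and let $v>0$. For almost every lattice $\Lambda\subseteq\R^{2d}$ of covolume $v$, the system $\cG(\bg,\Lambda)$ is complete if and only if $v\le m$, and it is $\ell^2$-independent if and only if $v\ge m$.}
\vspace{3mm}

More precise versions are Theorems~\ref{main} and~\ref{type}. We add some comments.

(i) For $m=1$ the only hypothesis is $g\neq0$. The window may be unbounded or supported on a nowhere dense set, and the Gabor system need not be a Bessel sequence. The critical value $v=m$ is included.

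(ii) The exceptional set depends on the windows, and it can be dense in $X_v$. There are windows that fail over every separable lattice, however dense (Example~\ref{cantor}).

(iii) Much less randomness is needed than the statement suggests. For $d=1$, almost every rotation of any given lattice will do. For $d\ge2$, almost every symplectic image of a given lattice will do, unless the symplectic form on that lattice is proportional to an integral form. This exception is real (Example~\ref{resonant}).

(iv) For $v=m$ and almost every $\Lambda$, the polar decomposition of the synthesis operator converts $\cG(\bg,\Lambda)$ into an orthonormal basis of the form $\cG(\mathbf h,\Lambda)$. So, for the Heisenberg group, any non-zero function can serve as the starting point for a basis of the kind sought in \cite{GR}. By the Balian--Low theorem, now known for all nilpotent groups \cite{EvV}, the resulting generator is not a Schwartz function.

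(v) The theorem carries over to two-step nilpotent groups. It is false for the three-step Dynin--Folland group, which is the principal example of \cite{GR} (Examples~\ref{two} and~\ref{three}).

The proof studies the von Neumann dimension of the closed span, a tool that goes back to Rieffel \cite{Ri} in this subject. Multiplication by the chirp $e^{\pi is|t|^2}$ extends boundedly to $\operatorname{Im}s>0$, whatever the window. We combine this with a boundary uniqueness theorem for the dimension, modeled on the theorem of F.\ and M.\ Riesz. It rests on the subharmonicity of Fuglede--Kadison determinants, an idea due to Brown \cite{Br}. Ergodicity then shows that almost every lattice does as well as the best one. A similar interplay of semicontinuity and homogeneous dynamics was used by Entov and Verbitsky \cite{EV} for symplectic packings. Finally, we find nearly optimal lattices by induction on $d$, with a partial Zak transform.

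Outlook: Theorem 0 does not assert frame bounds, and we do not know whether every non-zero Schwartz function generates a frame over almost every lattice of covolume less than one. We do obtain a stable inequality for every window once the lattice is thickened by an arbitrarily small amount (Corollary~\ref{thick}).

Section~2 treats the integer lattice in dimension one as a model case. Section~3 collects what we need about dimensions, determinants and flows on the space of lattices. Section~4 contains the main theorems and their proofs, and Section~5 is devoted to examples.

\section{Warm-Up}

\subsection{Chirps and the Integer Lattice}
Let $Q=[0,1)^2$. The Zak transform
\begin{equation}\label{zak}
 Zf(\omega)=\sum_{k\in\Z}f(x+k)e^{-2\pi ik\xi},\qquad \omega=(x,\xi)\in Q,
\end{equation}
is unitary from $L^2(\R)$ onto $L^2(Q)$. It satisfies
\begin{equation}\label{zak2}
 Z(\pi(k,l)f)=e_{k,l}\,Zf,\qquad e_{k,l}(x,\xi)=(-1)^{kl}e^{2\pi i(lx-k\xi)},\quad k,l\in\Z .
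\end{equation}
Hence $\cG(f,\Z^2)$ is complete exactly when $Zf\ne0$ almost everywhere. In that case $Z^{-1}(Zf/|Zf|)$ generates an orthonormal basis.

\begin{ex}
Let $g\in L^1(\R)\cap L^2(\R)$ and put $g_s(t)=e^{\pi ist^2}g(t)$. If the integer translates of $\{g\ne0\}$ cover $\R$, then $\cG(g_s,\Z^2)$ is complete for almost every $s\in\R$.
\end{ex}

\begin{proof}
For almost every $(x,\xi)\in Q$ we have $0<\sum_k|g(x+k)|<\infty$, and the numbers $(x+k)^2$ are distinct. Then
\[
 s\mapsto Zg_s(x,\xi)=\sum_k g(x+k)e^{-2\pi ik\xi}e^{\pi is(x+k)^2}
\]
is bounded and continuous for $\operatorname{Im}s\ge0$, holomorphic for $\operatorname{Im}s>0$, and not identically zero. By the theorem of F.\ and M.\ Riesz its real zeros form a null set. Fubini's theorem finishes the proof.
\end{proof}

Three features of this argument will guide us.

(a) No regularity of $g$ is involved. The analyticity comes from the positivity of $t^2$.

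(b) Applying a chirp to the window amounts to shearing the lattice. The shears of $\Z^2$ form a closed curve in $X_1$, and this is why a support condition appears. The shears of a typical lattice are dense.

(c) Over a typical lattice the time-frequency shifts do not commute, and there is no scalar function like $Zg$. A determinant will take its place.

\section{Some Tools from Time-Frequency Analysis and Ergodic Theory}

\subsection{Time-Frequency Shifts}
The facts in this subsection can be found in \cite{Fo,Gr}. With the symplectic form $[(x,\xi),(y,\eta)]=\xi\cdot y-x\cdot\eta$ we have
\[
 \pi(z)\pi(w)=e^{\pi i[z,w]}\pi(z+w).
\]
The operators $\pi(z)$ act irreducibly and satisfy the orthogonality relations
\begin{equation}\label{moyal}
 \int_{\R^{2d}}\ip{f_1}{\pi(z)g_1}\overline{\ip{f_2}{\pi(z)g_2}}\,dz=\ip{f_1}{f_2}\overline{\ip{g_1}{g_2}} .
\end{equation}
Let $\cS$ be the Schwartz class. If $f,g\in\cS$, then $z\mapsto\ip{f}{\pi(z)g}$ is a Schwartz function. If $f\in\cS$ and $g\in\lrd$, then its restriction to any lattice is square-summable.

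For every $S$ in the symplectic group $\Sp=\Sp(2d,\R)$ there is a unitary operator $\mu(S)$ with
\[
 \mu(S)\pi(z)\mu(S)^{-1}=\pi(Sz).
\]
It preserves $\cS$ and commutes with the reflection $f(t)\mapsto f(-t)$. For the shear $u_s(x,\xi)=(x,\xi+sx)$, $s\in\R$, we may take $\mu(u_s)$ to be multiplication by $e^{\pi is|t|^2}$.

\subsection{The Rank of a Gabor System}
Fix a lattice $\Lambda$ and $\bg\in\lrd^m$, not necessarily linearly independent. Let $V=V(\bg,\Lambda)$ be the closed span of $\cG(\bg,\Lambda)$ and let $P_V$ be the orthogonal projection onto $V$.

Let $(\delta_{\lambda,j})$ be the standard basis of $\ell^2=\ell^2(\Lambda\times\{1,\dots,m\})$, and define unitaries by $L_\lambda\delta_{\kappa,j}=e^{\pi i[\lambda,\kappa]}\delta_{\lambda+\kappa,j}$. The bounded operators that commute with all $L_\lambda$ form a von Neumann algebra $\cM$. It carries the faithful normal trace
\[
 \tau(T)=\sum_{j=1}^m\ip{T\delta_{0,j}}{\delta_{0,j}},\qquad \tau(I)=m .
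\]
The map $\delta_{\lambda,j}\mapsto\pi(\lambda)g_j$, defined on finitely supported sequences, has the adjoint $f\mapsto(\ip{f}{\pi(\lambda)g_j})_{\lambda,j}$. The domain of the adjoint contains $\cS$, so the map is closable. Its closure $D$ is the \emph{synthesis operator}, and $DL_\lambda=\pi(\lambda)D$.

Write $D=UB$ for the polar decomposition, with $B=(D^*D)^{1/2}$. The partial isometry $U$ has kernel $\ker D$ and range $V$. By uniqueness of the decomposition, $UL_\lambda=\pi(\lambda)U$ and the spectral projections $E_B(\cdot)$ of $B$ lie in $\cM$. Put
\begin{equation}\label{h}
 \nu=\tau(E_B(\cdot)),\qquad h_j=U\delta_{0,j}.
\end{equation}
Then $\nu$ is a measure of mass $m$ on $[0,\infty)$ with $\int x^2\,d\nu=\sum_j\|g_j\|^2$. Since $U\delta_{\lambda,j}=\pi(\lambda)h_j$, the system $\cG(\mathbf h,\Lambda)$ is a Parseval frame for $V$. We call it the \emph{symmetric orthogonalization} of $\cG(\bg,\Lambda)$.

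\begin{dfn}
The \emph{rank} of $\cG(\bg,\Lambda)$ is the number
\[
 r(\bg,\Lambda)=\nu\bigl((0,\infty)\bigr)=\sum_{j=1}^m\|h_j\|^2 .
\]
\end{dfn}

The next lemma is essentially standard; compare \cite{Be} and \cite[\S4.2]{GR}. We give the proof because $D$ may be unbounded.

\begin{lem}\label{rank}
\begin{itemize}
\item[(i)] For every unit vector $\phi\in\lrd$ and every fundamental domain $\Sigma$ of $\Lambda$,
\[
 r(\bg,\Lambda)=\int_\Sigma\|P_V\pi(z)\phi\|^2\,dz .
\]
\item[(ii)] $r(\bg,\Lambda)\le\covol(\Lambda)$, with equality if and only if $\cG(\bg,\Lambda)$ is complete.
\item[(iii)] $r(\bg,\Lambda)\le m$. Equality holds if and only if $\ker D=\{0\}$, and this holds if and only if $\cG(\bg,\Lambda)$ is $\ell^2$-independent.
\item[(iv)] The rank depends on the windows only through their linear span. Moreover, $r(\pi(z)\bg,\Lambda)=r(\bg,\Lambda)=r(\mu(S)\bg,S\Lambda)$ for $z\in\R^{2d}$ and $S\in\Sp$.
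\item[(v)] The rank is lower semicontinuous in the pair $(\bg,\Lambda)$, where the windows carry the $L^2$-norm.
\end{itemize}
\end{lem}

\begin{proof}
(i) We have $\|P_V\pi(z)\phi\|^2=\sum_{\lambda,j}|\ip{\pi(z-\lambda)\phi}{h_j}|^2$. Integrate over $\Sigma$ and use \eqref{moyal}.

(ii) The inequality follows from (i). By continuity, equality means that $\pi(z)\phi\in V$ for all $z$. By irreducibility this means $V=\lrd$.

(iii) We have $m-r(\bg,\Lambda)=\tau(E_B(\{0\}))$, and $E_B(\{0\})$ is the projection onto $\ker D$. This gives the inequality and the first equivalence. Let
\[
 K=\{c\in\ell^2\mid \ip{c}{D^*f}=0\text{ for all }f\in\cS\}.
\]
Then $\ell^2$-independence means $K=\{0\}$, and $\ker D\subseteq K$. The space $K$ is closed and invariant under all $L_\lambda$, so $P_K\in\cM$.

Suppose that $\ker D=\{0\}$. If $c\in K$ lies in the range of $E_B([0,n])$, then $c$ is in the domain of $D$ and $Dc\perp\cS$, whence $c=0$. Thus $E_B((n,\infty))$ is injective on $K$. The polar decomposition of $E_B((n,\infty))P_K$ in $\cM$ then gives $\tau(P_K)\le\nu((n,\infty))$. Letting $n\to\infty$ we get $K=\{0\}$.

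(iv) These claims follow from (i). The space $V$ depends only on the span of the windows. In the other two cases it is replaced by $\pi(z)V$ and by $\mu(S)V$, and we replace $\phi$ by $\pi(z)\phi$ and by $\mu(S)\phi$.

(v) For $\Lambda=A\Z^{2d}$, part (i) reads
\[
 r(\bg,\Lambda)=|\det A|\int_{[0,1)^{2d}}\Bigl(1-\inf_c\Bigl\|\pi(Az)\phi-\sum_{k,j}c_{k,j}\pi(Ak)g_j\Bigr\|^2\Bigr)dz,
\]
where $c$ runs over the finitely supported sequences. The integrand is non-negative, and it is a supremum of continuous functions of $(\bg,A)$. Now apply Fatou's lemma.
\end{proof}

\subsection{Determinants}
We keep $\Lambda=A\Z^{2d}$ fixed. With $\psi(x)=\log(1+x^2)$ and $\nu$ as in \eqref{h}, define
\[
 J(\bg)=\int\psi\,d\nu .
\]
This is the logarithm of the Fuglede--Kadison determinant of $I+D^*D$. Jensen's inequality, applied to the spectral measure of each $\delta_{0,j}$, gives
\begin{equation}\label{Jbound}
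 0\le J(\bg)\le\sum_j\log(1+\|g_j\|^2).
\end{equation}
For $a\in\C$ we have $J(a\bg)=\int\log(1+|a|^2x^2)\,d\nu(x)$. If $a^2\geq e$, then $\log(1+a^2x^2)/(2\log a)\le 1+\psi(x)$. Dominated convergence therefore yields
\begin{equation}\label{Jlimit}
 \lim_{a\to+\infty}\frac{J(a\bg)}{2\log a}=r(\bg,\Lambda).
\end{equation}

We need the following version of Szeg\H o's limit theorem. Let $F_n=A\{0,\dots,n-1\}^{2d}$, and let $G_n(\bg)$ be the Gram matrix of the vectors $\pi(\lambda)g_j$ with $\lambda\in F_n$ and $1\le j\le m$.

\begin{lem}\label{szego}
$\displaystyle J(\bg)=\lim_{n\to\infty}\frac1{\#F_n}\log\det\bigl(I+G_n(\bg)\bigr)$.
\end{lem}

\begin{proof}
Let $P$ be the projection of $\ell^2$ onto the sequences supported over $F_n$. Then $G_n(\bg)$ represents the form $\|Bc\|^2$ on the range of $P$. For a unit vector $e$, let $\nu_e=\ip{E_B(\cdot)e}{e}$. Since $E_B(\cdot)$ commutes with the $L_\lambda$, every orthonormal basis $(e_k)$ of the range of $P$ satisfies
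\[
 \sum_k\nu_{e_k}=\operatorname{tr}\bigl(PE_B(\cdot)P\bigr)=\#F_n\cdot\nu .
\]

First let $(e_k)$ diagonalize the form $\|Bc\|^2$. By Jensen's inequality,
\[
 \log\det(I+G_n)=\sum_k\log\Bigl(1+\int x^2d\nu_{e_k}\Bigr)\ge\sum_k\int\psi\,d\nu_{e_k}=\#F_n\cdot J(\bg).
\]

Next let $(e_k)$ be an eigenbasis of $PBP$ in the range of $P$, with eigenvalues $b_k\geq0$. Put $\varepsilon_k=\|(B-b_k)e_k\|=\|(I-P)Be_k\|$. Because $B\delta_{\lambda,j}=L_\lambda B\delta_{0,j}$, the Hilbert--Schmidt norm of $(I-P)BP$ satisfies
\[
 \sum_k\varepsilon_k^2=\sum_{i,j=1}^m\sum_{\kappa\in\Lambda}|\ip{B\delta_{0,j}}{\delta_{\kappa,i}}|^2\ \#\{\lambda\in F_n\mid\lambda+\kappa\notin F_n\}=o(\#F_n).
\]
The last step is dominated convergence. By the Cauchy--Schwarz inequality, $\sum_k\varepsilon_k=o(\#F_n)$.

The function $\psi$ is $1$-Lipschitz, and both $\bigl|\,\|Be_k\|-b_k\bigr|$ and $\int|x-b_k|\,d\nu_{e_k}$ are at most $\varepsilon_k$. Hadamard's inequality now gives
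\[
 \log\det(I+G_n)\le\sum_k\psi(\|Be_k\|)\le\sum_k\Bigl(\int\psi\,d\nu_{e_k}+2\varepsilon_k\Bigr)=\#F_n\cdot J(\bg)+o(\#F_n).\qedhere
\]
\end{proof}

\subsection{Flows on the Space of Lattices}
The invariant probability measure on $X_v$ is positive on non-empty open sets. We use two theorems from homogeneous dynamics.

\emph{Moore's theorem} \cite{Mo}: every closed non-compact subgroup of $\SL(2d,\R)$ acts ergodically on $X_v$. In particular the flow $(u_s)_{s\in\R}$ is ergodic.

\emph{Ratner's theorem} \cite{Ra}: let $H\le\SL(2d,\R)$ be a connected Lie subgroup generated by unipotent one-parameter subgroups, and let $\Lambda\in X_v$. Then the closure of $H\Lambda$ is $H'\Lambda$ for a closed connected subgroup $H'\supseteq H$ in which the stabilizer of $\Lambda$ is a lattice.

Ratner's theorem is needed only for Theorem~\ref{type}(ii), through the following consequence, which we take from \cite{EV}. Call $\Lambda$ \emph{resonant} if some non-zero real multiple of $[\cdot,\cdot]$ takes only integer values on $\Lambda\times\Lambda$.

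\begin{lem}\label{dense}
If $d\geq2$ and $\Lambda\in X_v$ is not resonant, then $\Sp\cdot\Lambda$ is dense in $X_v$.
\end{lem}

\begin{proof}
The quotient $\mathfrak{sl}(2d,\R)/\mathfrak{sp}(2d,\R)$ is the irreducible $\Sp$-module of primitive $2$-forms. So for $H=\Sp$ the group $H'$ is either $\SL(2d,\R)$ or $\Sp$.

In the second case the stabilizer of $\Lambda$ is a lattice in $\Sp$, hence Zariski dense by Borel's density theorem. The alternating forms that it preserves are then exactly the multiples of $[\cdot,\cdot]$. In a basis of $\Lambda$ the stabilizer consists of integer matrices, so these forms are the solutions of a system of rational linear equations. Hence $\Lambda$ is resonant.
\end{proof}

\section{Gabor Systems of Maximal Rank}

By Lemma~\ref{rank} the rank never exceeds $\min\{m,\covol(\Lambda)\}$. Our main theorems state that it is usually equal to this bound.

\begin{thm}[Generic Lattice]\label{main}
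Let $g_1,\dots,g_m\in\lrd$ be linearly independent and let $v>0$. Then
\begin{equation}\label{max}
 r(\bg,\Lambda)=\min\{m,v\}
\end{equation}
for all $\Lambda$ in a dense $G_\delta$-subset of $X_v$ of full measure. For these lattices the following hold.
\begin{itemize}
\item[(i)] If $v\le m$, then $\cG(\bg,\Lambda)$ is complete, and its symmetric orthogonalization is a Parseval frame for $\lrd$.
\item[(ii)] If $v\ge m$, then $\cG(\bg,\Lambda)$ is $\ell^2$-independent, and its symmetric orthogonalization is an orthonormal system.
\item[(iii)] If $v=m$, then the symmetric orthogonalization is an orthonormal basis of $\lrd$.
\end{itemize}
\end{thm}

\begin{thm}[Prescribed Symplectic Type]\label{type}
Let $g_1,\dots,g_m\in\lrd$ be linearly independent and let $\Lambda\in X_v$.
\begin{itemize}
\item[(i)] If $d=1$, then $r(\bg,S\Lambda)=\min\{m,v\}$ for almost every rotation $S$.
\item[(ii)] If $d\ge2$ and $\Lambda$ is not resonant, then $r(\bg,S\Lambda)=\min\{m,v\}$ for almost every $S\in\Sp$ with respect to Haar measure.
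\end{itemize}
\end{thm}

Theorem 0 follows from Theorem~\ref{main} and Lemma~\ref{rank}(ii), (iii). The proof has four steps.
\begin{itemize}
\item[1.] Prove a boundary uniqueness theorem for the rank.
\item[2.] Deduce that almost every lattice attains the supremum of the rank over $X_v$.
\item[3.] Settle the case $d=1$.
\item[4.] Pass from dimension $d-1$ to dimension $d$.
\end{itemize}

\subsection{The Generic Rank Is the Largest Rank}
We write $|Y|$ and $d\zeta$ for normalized arc length on the unit circle $\mathbb T$.

\begin{prop}[Step 1. Boundary Uniqueness]\label{step1}
Fix a lattice $\Lambda$. Let $s\mapsto\bg(s)$ be a bounded holomorphic map from the open unit disc to $\lrd^m$, with radial limits $\bg(\zeta)$ in norm for almost every $\zeta\in\mathbb T$. Then
\[
 r(\bg(\zeta),\Lambda)\ge r(\bg(0),\Lambda)\qquad\text{for almost every }\zeta\in\mathbb T.
\]
\end{prop}

\begin{proof}
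We first claim that every such map satisfies
\begin{equation}\label{poisson}
 J(\bg(0))\le\int_{\mathbb T}J(\bg(\zeta))\,d\zeta .
\end{equation}
Fix $n$. The matrix $I+G_n(\bg(s))$ is the Gram matrix of the vectors
\[
 \delta_{\lambda,j}\oplus\pi(\lambda)g_j(s)\in\ell^2\oplus\lrd,\qquad \lambda\in F_n,\ 1\le j\le m .
\]
Its determinant is the squared norm of their exterior product, which is a holomorphic function of $s$ with values in a Hilbert space. Hence
\[
 J_n(s)=\frac1{\#F_n}\log\det\bigl(I+G_n(\bg(s))\bigr)
\]
is subharmonic. By Hadamard's inequality, $0\le J_n(s)\le\sum_j\log(1+\|g_j(s)\|^2)$, so the $J_n$ are uniformly bounded. Apply the sub-mean value inequality on circles of radius $\rho<1$. Let $\rho\to1$ and then $n\to\infty$. Bounded convergence and Lemma~\ref{szego} give \eqref{poisson}.

Now let $Y\subseteq\mathbb T$ have positive measure and let $a>1$. The outer function
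\[
 q(s)=\exp\Bigl(\log a\int_Y\frac{\zeta+s}{\zeta-s}\,d\zeta\Bigr)
\]
is bounded and satisfies $q(0)=a^{|Y|}$. Its radial limits have modulus $a$ almost everywhere on $Y$ and modulus $1$ almost everywhere off $Y$. Applying \eqref{poisson} to $q(s)\bg(s)$ we obtain
\[
 J\bigl(a^{|Y|}\bg(0)\bigr)\le\int_YJ(a\bg(\zeta))\,d\zeta+\int_{\mathbb T\setminus Y}J(\bg(\zeta))\,d\zeta .
\]
Divide by $2\log a$ and let $a\to\infty$. By \eqref{Jlimit}, with domination provided by \eqref{Jbound},
\[
 |Y|\;r(\bg(0),\Lambda)\le\int_Y r(\bg(\zeta),\Lambda)\,d\zeta .
\]
The set on which $r(\bg(\zeta),\Lambda)<r(\bg(0),\Lambda)$ is measurable by Lemma~\ref{rank}(v). If it had positive measure, it would violate this inequality.
\end{proof}

\begin{prop}[Step 2. Shears]\label{step2}
Let $\bg\in\lrd^m$.
\begin{itemize}
\item[(i)] For every lattice $\Lambda$, the function $s\mapsto r(\bg,u_s\Lambda)$ is equal to its supremum for almost every $s\in\R$.
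\item[(ii)] The function $\Lambda\mapsto r(\bg,\Lambda)$ is equal to its supremum over $X_v$ almost everywhere on $X_v$.
\item[(iii)] For every lattice $\Lambda$, the function $S\mapsto r(\bg,S\Lambda)$ is equal to its supremum almost everywhere on $\Sp$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Put $\bg_s=e^{\pi is|t|^2}\bg$. This map is bounded and norm continuous for $\operatorname{Im}s\ge0$, and holomorphic for $\operatorname{Im}s>0$. For real $s$, Lemma~\ref{rank}(iv) gives $r(\bg_s,\Lambda)=r(\bg,u_{-s}\Lambda)$.

Let $c$ be the essential infimum of $r(\bg_s,\Lambda)$ over $s\in\R$. If $\operatorname{Im}s_0>0$, map the disc conformally onto the upper half-plane so that $0$ goes to $s_0$. Proposition~\ref{step1} then shows that $r(\bg_{s_0},\Lambda)\le c$. By lower semicontinuity this inequality persists for every real $s_0$. So the supremum over $\R$ equals the essential infimum.

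(ii) Put $R(\Lambda)=r(\bg,\Lambda)$ and $R^*(\Lambda)=\sup_sR(u_s\Lambda)$. Both functions are lower semicontinuous, and $R^*$ is invariant under the flow. By (i), every orbit spends a null set of times in $\{R\neq R^*\}$. Fubini's theorem and the invariance of the measure show that $R=R^*$ almost everywhere. By Moore's theorem, $R$ is therefore equal to a constant almost everywhere.

For $c<\sup R$ the set $\{R>c\}$ is open and non-empty, so it has positive measure. The constant must therefore be $\sup R$.

(iii) Put $\Phi(S)=r(\bg,S\Lambda)$ and fix $T\in\Sp$. We have
\[
 \Phi(Tu_sT^{-1}S)=r\bigl(\mu(T)^{-1}\bg,\,u_sT^{-1}S\Lambda\bigr).
\]
By (i) and the Fubini argument of (ii), $\Phi$ agrees almost everywhere with a function that is invariant under left translation by all $Tu_sT^{-1}$. The elements $Tu_sT^{-1}$, with $T\in\Sp$ and $s\in\R$, generate a non-central normal subgroup, which is all of $\Sp$. Thus the class of $\Phi$ in $L^\infty(\Sp)$ is fixed by every left translation, and $\Phi$ is constant almost everywhere. As in (ii), the constant is $\sup\Phi$.
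\end{proof}

\subsection{Dimension One}
Let $\cF^2$ be the space of entire functions on $\C$ with $\int|F(z)|^2e^{-\pi|z|^2}dz<\infty$, where $dz$ is area measure. The Bargmann transform is unitary from $L^2(\R)$ onto $\cF^2$. It carries $\pi(x,\xi)$ to
\[
 \beta_aF(z)=e^{\pi\bar az-\pi|a|^2/2}F(z-a),\qquad a=x-i\xi;
\]
see \cite{Fo,Gr}. In this subsection we regard windows as elements of $\cF^2$ and lattices as subsets of $\C$.

We start with one special tuple. The argument is the classical one of \cite{Pe}, with multiplicities as in \cite{BS,GL09}.

\begin{lem}\label{mono}
For $\mathbf e=(1,z,\dots,z^{m-1})$ and every lattice $\Lambda\subseteq\C$ of covolume $v$, we have $r(\mathbf e,\Lambda)=\min\{m,v\}$.
\end{lem}

\begin{proof}
The monomials are orthogonal in $\cF^2$. Hence $F$ is orthogonal to $\beta_\lambda z^j$ for all $j<m$ exactly when $F$ vanishes to order at least $m$ at $\lambda$.

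Multiplying the Weierstrass sigma function of $\Lambda$ by a suitable factor $e^{cz^2}$, we obtain an entire function $\sigma$ whose zeros are simple and are exactly the points of $\Lambda$, and for which
\[
 p(z)=|\sigma(z)|e^{-\pi|z|^2/(2v)}
\]
is $\Lambda$-periodic \cite{Pe,GL09}.

Let $v\le m$ and $F\perp V(\mathbf e,\Lambda)$. Then $F=\sigma^mH$ with $H$ entire, and
\[
 \int|H|^2p^{2m}\,dz\le\int|H|^2p^{2m}e^{\pi(m/v-1)|z|^2}\,dz=\|F\|^2<\infty .
\]
Choose a closed annulus $\mathcal A$ that misses $\Lambda$ and surrounds a closed fundamental parallelogram $\Sigma$. On $\Lambda+\mathcal A$ the function $p$ is bounded below by a positive constant. By Cauchy's formula,
\[
 \sup_{\lambda+\Sigma}|H|^2\le C\int_{\lambda+\mathcal A}|H|^2p^{2m}\,dz,
\]
with $C$ independent of $\lambda\in\Lambda$. The right side tends to $0$ as $\lambda\to\infty$, so $H=0$ by Liouville's theorem. The system is complete and its rank is $v$.

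Let $v>m$. The entire functions $\sigma^m/z^k$, $k=1,\dots,m$, belong to $\cF^2$. They vanish to order $m$ on $\Lambda\setminus\{0\}$ and to order exactly $m-k$ at $0$. Suitable linear combinations of them are therefore mapped by $D^*$ to the vectors $\delta_{0,j}$. The range of $D^*$ is invariant under all $L_\lambda$, so it is dense. Thus $\ker D=\{0\}$ and the rank is $m$.
\end{proof}

\begin{prop}[Step 3. Rotations]\label{step3}
Theorem~\ref{type}(i) holds. Consequently, for $d=1$ the identity \eqref{max} holds almost everywhere on $X_v$.
\end{prop}

\begin{proof}
Let $G_0,\dots,G_{m-1}\in\cF^2$ be linearly independent. Their Wronskian is not identically zero. By Lemma~\ref{rank}(iv), applying one shift $\beta_a$ to all of them does not change the rank over any lattice. So we may assume that the Wronskian does not vanish at $0$. After a change of basis in their span,
\[
 G_j(z)=z^j+\sum_{n\ge m}a_{jn}z^n,\qquad 0\le j<m .
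\]
For $|s|\le1$ define
\[
 G_j^s(z)=z^j+\sum_{n\ge m}a_{jn}s^{n-j}z^n .
\]
The $\cF^2$-valued map $s\mapsto G_j^s$ is continuous on the closed disc and holomorphic inside, and $\mathbf G^0=\mathbf e$. By Proposition~\ref{step1} and Lemma~\ref{mono},
\[
 r(\mathbf G^\zeta,\Lambda)=\min\{m,v\}\qquad\text{for almost every }\zeta\in\mathbb T .
\]
For $|\zeta|=1$ we have $G_j^\zeta=\zeta^{-j}R_\zeta G_j$, where $R_\zeta F(z)=F(\zeta z)$. The operator $R_\zeta$ is unitary and satisfies $R_\zeta\beta_aR_\zeta^{-1}=\beta_{\bar\zeta a}$. By Lemma~\ref{rank}(iv), $r(\mathbf G^\zeta,\Lambda)=r(\mathbf G,\zeta\Lambda)$. This proves the first claim.

The second claim follows by Fubini's theorem, because rotations preserve the measure on $X_v$.
\end{proof}

\subsection{Induction on the Dimension}
Let $d\ge2$. We split off the first variable, so that $\R^{2d}=\R^2\times\R^{2d-2}$ and $\pi(z_1,z')=\pi(z_1)\otimes\pi(z')$. Applied in the first variable, formula \eqref{zak} defines a unitary operator
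\[
 Z:\lrd\to L^2\bigl(Q;L^2(\R^{d-1})\bigr).
\]
By \eqref{zak2},
\[
 Z\bigl(\pi((k,l),z')f\bigr)(\omega)=e_{k,l}(\omega)\,\pi(z')Zf(\omega).
\]
For $f,g\in\lrd$ put $\Gamma(f,g)(\omega)=\ip{Zf(\omega)}{Zg(\omega)}$. Then
\begin{equation}\label{gamma}
 \|\Gamma(f,g)\|_{L^1(Q)}\le\|f\|\,\|g\|,\qquad
 \int_Q\Gamma(f,g)\,\overline{e_{k,l}}\,d\omega=\ip{f}{\pi((k,l),0)g}.
\end{equation}

\begin{lem}\label{fibre}
For $\bff\in\lrd^m$ and every lattice $\Lambda'\subseteq\R^{2d-2}$,
\[
 r(\bff,\Z^2\times\Lambda')\ge\int_Q r(Z\bff(\omega),\Lambda')\,d\omega .
\]
\end{lem}

\begin{proof}
Write $V=V(\bff,\Z^2\times\Lambda')$ and $V_\omega=V(Z\bff(\omega),\Lambda')$. Suppose that $f\perp V$. By \eqref{gamma}, each of the countably many functions $\Gamma(f,\pi(0,\lambda')f_j)$, $\lambda'\in\Lambda'$, has vanishing Fourier coefficients. Hence $Zf(\omega)\perp V_\omega$ for almost every $\omega$.

Applying this to $f=y-P_Vy$ for $y\in\lrd$, we find that $Zy(\omega)$ and $Z(P_Vy)(\omega)$ have the same projection onto $V_\omega$. Therefore
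\begin{equation}\label{proj}
 \|P_Vy\|^2=\int_Q\|Z(P_Vy)(\omega)\|^2d\omega\ge\int_Q\|P_{V_\omega}Zy(\omega)\|^2d\omega .
\end{equation}
Take $y=\pi(z_1,z')(1_{[0,1)}\otimes\phi')$ with a unit vector $\phi'\in L^2(\R^{d-1})$. The first factor of $y$ has modulus one on an interval of length one and vanishes elsewhere. So $Zy(\omega)$ is a unimodular multiple of $\pi(z')\phi'$. Integrate \eqref{proj} over $(z_1,z')\in Q\times\Sigma'$, where $\Sigma'$ is a fundamental domain of $\Lambda'$, and use Lemma~\ref{rank}(i) on both sides.
\end{proof}

The fibres $Z\bg(\omega)$ of an independent tuple need not be independent. They become so after a suitable symplectic transformation. The point is that for $d\geq2$ two vectors of symplectic product one can span a lattice whose non-zero vectors are all long.

\begin{lem}\label{spread}
There is a sequence $S_N\in\Sp$ such that the operators $M_N=\mu(S_N)^{-1}$ satisfy
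\[
 \Gamma(M_Nf,M_Ng)\to\ip fg\quad\text{in }L^1(Q)\qquad\text{for all }f,g\in\lrd .
\]
\end{lem}

\begin{proof}
Let $b_1,b_2$ be the first two standard basis vectors of $\R^d$. In the coordinates $(x,\xi)$ put
\[
 p_N=(Nb_1,0),\qquad q_N=(Nb_2,N^{-1}b_1).
\]
Then $[p_N,q_N]=[(b_1,0),(0,b_1)]=-1$. Completing both pairs to symplectic bases, we find $S_N\in\Sp$ with $S_N(b_1,0)=p_N$ and $S_N(0,b_1)=q_N$.

By \eqref{gamma}, the Fourier coefficients of $\Gamma(M_Nf,M_Ng)$ are the numbers $\ip{f}{\pi(kp_N+lq_N)g}$. Moreover, $|kp_N+lq_N|\ge N\sqrt{k^2+l^2}$. If $f,g\in\cS$, it follows that
\[
 \|\Gamma(M_Nf,M_Ng)-\ip fg\|_{L^1(Q)}\le\sum_{(k,l)\ne(0,0)}|\ip{f}{\pi(kp_N+lq_N)g}|\to0 .
\]
The $L^1$-bound in \eqref{gamma} is uniform in $N$, so the general case follows by density.
\end{proof}

\begin{prop}[Step 4. Induction]\label{step4}
Let $d\ge2$ and fix $m$ and $v$. Assume that in dimension $d-1$ the identity \eqref{max} holds almost everywhere for every linearly independent $m$-tuple. Then every linearly independent $m$-tuple $\bg$ in $\lrd$ satisfies
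\[
 \sup_{\Lambda\in X_v}r(\bg,\Lambda)=\min\{m,v\}.
\]
\end{prop}

\begin{proof}
Let $Q_N$ be the set of $\omega\in Q$ for which the tuple $Z(M_N\bg)(\omega)$ is linearly independent. By Lemma~\ref{spread}, the Gram matrix of this tuple converges in measure to the Gram matrix of $\bg$, which is invertible. Hence the measure $|Q_N|$ tends to $1$.

Let $X_v'$ be the space of lattices of covolume $v$ in $\R^{2d-2}$. The function $(\omega,\Lambda')\mapsto r(Z(M_N\bg)(\omega),\Lambda')$ is measurable by Lemma~\ref{rank}(v). For $\omega\in Q_N$ it equals $\min\{m,v\}$ for almost every $\Lambda'\in X_v'$, by hypothesis. Fubini's theorem provides $\Lambda_N'\in X_v'$ with
\[
 \int_Qr\bigl(Z(M_N\bg)(\omega),\Lambda'_N\bigr)\,d\omega\ge|Q_N|\min\{m,v\}.
\]
The lattice $\Lambda_N=S_N(\Z^2\times\Lambda_N')$ belongs to $X_v$. By Lemmas~\ref{rank}(iv) and~\ref{fibre},
\[
 r(\bg,\Lambda_N)=r(M_N\bg,\Z^2\times\Lambda'_N)\ge|Q_N|\min\{m,v\}.
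\]
Now let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $d=1$ the identity \eqref{max} holds almost everywhere by Proposition~\ref{step3}. Propositions~\ref{step4} and~\ref{step2}(ii) carry this statement from dimension $d-1$ to dimension $d$.

The set on which \eqref{max} holds is the intersection of the open sets $\{r>\min\{m,v\}-1/n\}$. It is dense because it has full measure.

By Lemma~\ref{rank}(ii), (iii), the identity \eqref{max} gives completeness if $v\le m$ and $\ell^2$-independence if $v\ge m$. In the first case $U$ is onto, and in the second case $U$ is an isometry. Since $U\delta_{\lambda,j}=\pi(\lambda)h_j$, assertions (i)--(iii) follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{type}]
Part (i) is Proposition~\ref{step3}. For (ii), let $\varepsilon>0$. The set
\[
 \{\Lambda_1\in X_v\mid r(\bg,\Lambda_1)>\min\{m,v\}-\varepsilon\}
\]
is open, and it is non-empty by Theorem~\ref{main}. By Lemma~\ref{dense} it meets $\Sp\cdot\Lambda$. So $\sup_Sr(\bg,S\Lambda)=\min\{m,v\}$, and Proposition~\ref{step2}(iii) applies.
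\end{proof}

\subsection{Thickened Lattices}
Since $m$ is arbitrary, Theorem~\ref{main} also has consequences for sparse lattices. The following is a sampling inequality for the short-time Fourier transform with no condition on the window.

\begin{cor}\label{thick}
Let $g\in\lrd\setminus\{0\}$ and $v>0$. For almost every $\Lambda\in X_v$ and every non-empty open $\Lambda$-periodic set $O\subseteq\R^{2d}$ there is $c>0$ such that
\[
 \int_O|\ip{f}{\pi(z)g}|^2\,dz\ge c\|f\|^2\qquad\text{for all }f\in\lrd .
\]
\end{cor}

\begin{proof}
Let $B_\varepsilon$ be the open ball of radius $\varepsilon$ about $0$ in $\R^{2d}$, and let $W_\varepsilon$ be the span of $\pi(B_\varepsilon)g$. Every $W_\varepsilon$ is infinite-dimensional. Otherwise the $W_\varepsilon$ would coincide for all small $\varepsilon$. Their common value would be invariant under all small shifts, hence under all shifts, contradicting irreducibility.

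For each $n$, choose $m\geq v$ independent vectors in $\pi(B_{1/n})g$ and apply Theorem~\ref{main}. It follows that for almost every $\Lambda\in X_v$ the set $\pi(\Lambda+B_\varepsilon)g$ is complete for all $\varepsilon>0$. Fix such a lattice. After a shift of $f$ we may assume that $O\supseteq\Lambda+B_{2\varepsilon}$ for some $\varepsilon>0$.

Suppose that the inequality fails. Then there are unit vectors $f_n$ for which the left side tends to $0$. Choose a smooth $\Lambda$-periodic function $\chi\ge0$, $\chi\not\equiv0$, supported in $\Lambda+B_\varepsilon$. Expand it as
\[
 \chi(z)=\sum_{\gamma\in\Lambda^\circ}\chi_\gamma e^{2\pi i[\gamma,z]},\qquad \Lambda^\circ=\{\gamma\mid[\gamma,\Lambda]\subseteq\Z\},
\]
with $\sum|\chi_\gamma|<\infty$ and $\chi_0>0$. We have $e^{2\pi i[\gamma,z]}\ip{y}{\pi(z)f_n}=\ip{\pi(\gamma)y}{\pi(z)\pi(\gamma)f_n}$. So \eqref{moyal} gives, for all $y\in\lrd$,
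\[
 \int\chi(z)|\ip{y}{\pi(z)f_n}|^2dz=\ip{T_ny}{y},\qquad
 T_n=\sum_{\gamma\in\Lambda^\circ}\chi_\gamma\ip{f_n}{\pi(\gamma)f_n}\,\pi(\gamma).
\]
Along a subsequence all coefficients converge, and then $T_n$ converges in norm to a positive operator $T$. The mean of $\pi(z)T\pi(z)^*$ over a fundamental domain of $\Lambda$ is $\chi_0I$, so $T\ne0$. On the other hand, for $w\in\Lambda+B_\varepsilon$,
\[
 \ip{T_n\pi(w)g}{\pi(w)g}=\int\chi(z)|\ip{f_n}{\pi(w-z)g}|^2dz\le\|\chi\|_\infty\int_O|\ip{f_n}{\pi(z)g}|^2dz\to0 .
\]
Thus $T$ vanishes on a complete set, which is a contradiction.
\end{proof}

\section{Examples}

The first two examples show that the exceptional lattices in our theorems cannot be removed. The last two return to the nilpotent groups of \cite{GR}.

\begin{ex}[A Dense Exceptional Set]\label{cantor}
Let $K\subseteq\R^d$ be compact, nowhere dense and of positive measure, and let $g=1_K$. Suppose that the projection of $\Lambda$ to the $x$-variables is discrete. The corresponding translates of $K$ form a locally finite family, so their union misses a non-empty open set. Hence $\cG(g,\Lambda)$ is incomplete.

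This applies to every separable lattice $A_1\Z^d\times A_2\Z^d$. It also applies to the lattices $v^{1/(2d)}A\Z^{2d}$ with $A\in\SL(2d,\mathbb Q)$, which are dense in $X_v$. Nevertheless $\cG(g,\Lambda)$ is complete for almost every $\Lambda\in X_v$ whenever $v\le1$.
\end{ex}

\begin{ex}[A Resonant Lattice]\label{resonant}
Theorem~\ref{type}(ii) can fail for resonant lattices, even for the Gaussian $\varphi(t)=e^{-\pi|t|^2}$. We use a parity argument in the spirit of \cite{LN}. Let $d=2$ and
\[
 \Lambda_0=\{(x,\xi)\mid x\in\Z^2,\ \xi\in\Z\times2\Z\}.
\]
For $g\in\cS$, Poisson summation in $\xi$ gives the identity of distributions
\[
 \sum_{(x,\xi)\in\Lambda_0}(-1)^{x_1+\xi_1}e^{2\pi i\xi\cdot t}g(t-x)=\frac12\sum_{y\in(\frac12+\Z)\times\frac12\Z}\Bigl(\sum_{x\in\Z^2}(-1)^{x_1}g(y-x)\Bigr)\delta_y .
\]
If $g$ is even, the substitution $x\mapsto2y-x$ changes the sign of the inner sum, because $2y_1$ is odd. So the right side vanishes.

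Take $g=\mu(S)^{-1}\varphi$ and apply $\mu(S)$. For every $S\in\Sp$ we obtain a relation $\sum_{\lambda\in S\Lambda_0}c_\lambda\pi(\lambda)\varphi=0$ with $|c_\lambda|=1$. Identify $\lambda=(x,\xi)$ with $x-i\xi\in\C^2$. After the Bargmann transform the relation reads
\[
 \sum_{\lambda\in S\Lambda_0}c_\lambda e^{-\pi|\lambda|^2/2}e^{\pi\bar\lambda\cdot z}=0,\qquad z\in\C^2 .
\]
Replacing $z$ by $\rho z$ with $0<\rho<1$, and transforming back, yields
\[
 \sum_{\lambda\in S\Lambda_0}c_\lambda e^{-\pi(1-\rho^2)|\lambda|^2/2}\,\pi(\rho\lambda)\varphi=0 .
\]
These coefficients are summable. For $2^{-1/4}<\rho<1$ the lattice $\Lambda=\rho\Lambda_0$ has covolume $2\rho^4>1$, and yet $\cG(\varphi,S\Lambda)$ is $\ell^2$-dependent for every $S\in\Sp$.
\end{ex}

\begin{ex}[Two-Step Groups]\label{two}
Let $G$ be a connected, simply connected two-step nilpotent Lie group. Let $\varrho$ be an irreducible unitary representation that is square-integrable modulo the center $Z(G)$, with formal degree $d_\varrho$. Then $G/Z(G)$ is a vector space, on which the commutator and the central character define a symplectic form \cite{CG}.

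By the Stone--von Neumann theorem, $\varrho$ is equivalent to $\pi$ up to phase factors in symplectic coordinates. By \eqref{moyal}, Lebesgue measure in these coordinates is $d_\varrho$ times Haar measure. Theorem~\ref{main} therefore gives the following statement.

Let $\eta_1,\dots,\eta_m$ be linearly independent vectors in the representation space and let $v>0$. For almost every lattice $\Gamma\le G/Z(G)$ of covolume $v$, the vectors $\varrho(\gamma)\eta_j$, $\gamma\in\Gamma$, are complete if and only if $d_\varrho v\le m$. If $d_\varrho v=m$, their symmetric orthogonalization is an orthonormal basis.
\end{ex}

\begin{ex}[The Dynin--Folland Group]\label{three}
Let $G$ be the seven-dimensional three-step group studied in \cite[\S5]{GR}. The non-zero brackets of its Lie algebra are
\begin{gather*}
 [X_3,Y_1]=[X_2,Y_2]=[X_1,Y_3]=Z,\\
 [X_2,Y_3]=\tfrac12Y_1,\qquad [X_3,Y_3]=-\tfrac12Y_2,\qquad [X_3,X_2]=X_1 .
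\end{gather*}
The quotient $N=G/Z(G)$ is the free two-step nilpotent group on the generators $Y_3,X_2,X_3$. Each representation $\varrho$ that is square-integrable modulo the center is induced from a character of the abelian normal subgroup $[G,G]$. It acts on $L^2(N/[N,N])=L^2(\R^3)$ by translations followed by multiplications with unimodular functions.

Let $\Gamma$ be a lattice in $N$ of covolume $v$. Its image $L$ in $N/[N,N]$ is a lattice, $\Gamma\cap[N,N]$ is a lattice in $[N,N]$, and $v$ is the product of their covolumes \cite[Ch.~5]{CG}. Lift a basis of $L$ to $\Gamma$. The three commutators of these lifts generate a sublattice of $\Gamma\cap[N,N]$. Its covolume is $c\,\covol(L)^2$, where $c>0$ depends only on the normalization of the measures. Hence
\[
 v\le c\,\covol(L)^3 .
\]
Now let $g\in C_c^\infty(\R^3)$ be non-zero, with support of measure less than $(v/c)^{1/3}$. The $L$-translates of the support leave a set of positive measure uncovered. So $\varrho(\Gamma)g$ is incomplete for \emph{every} lattice $\Gamma$ of covolume $v$.

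Such a smooth vector exists however small $v$ is. Thus the conclusion of Example~\ref{two} does not extend to nilpotent groups of step three.
\end{ex}

\end{document}
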